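\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{tcolorbox}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\operatorname{\mathbf E}}
\newcommand{\Prb}{\operatorname{\mathbf{Pr}}}
\newcommand{\Var}{\operatorname{\mathbf{Var}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\new}{\mathrm{new}}

\title{\Large Online Stochastic Matching: the Concavity of the Prophet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online stochastic matching, the online vertices of a bipartite graph are drawn i.i.d.\ from a known distribution, and the benchmark is the expected maximum matching. We give 1) a $0.749$-competitive algorithm for unweighted matching, vertex-weighted matching, and edge-weighted matching with free disposal, where the previous ratios were $0.716$, $0.716$ and $0.706$ (Huang, Shu, Yan, 2022), and 2) the exact optimal ratio, $1-e^{1-e}\approx 0.8206$, for unweighted instances in the limit where any two offline vertices share a vanishing expected number of online neighbors. The first result extends to offline agents with gross substitutes valuations. Both results rest on one property: the expected offline optimum is a concave function of the arrival rates.
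\end{abstract}

\section{Introduction}

Online bipartite matching was introduced by Karp, Vazirani, and Vazirani~\cite{KVV}, who showed that $1-1/e$ is the optimal competitive ratio for adversarial arrivals. Feldman, Mehta, Mirrokni, and Muthukrishnan~\cite{FMMM} asked how much better one can do when the online vertices are drawn independently from a known distribution. This problem is called \emph{online stochastic matching}, and its optimal ratio has been open since 2009.

For arbitrary arrival rates, Manshadi, Oveis Gharan, and Saberi~\cite{MOS} obtained the ratio $0.702$. It was raised to $0.706$ by Jaillet and Lu~\cite{JL}, to $0.711$ by Huang and Shu~\cite{HS}, and to $0.716$ by Huang, Shu, and Yan~\cite{HSY}. The last ratio also holds with weights on the offline vertices, and the same paper gives $0.706$ for edge weights with free disposal. If all arrival rates are integers, $0.7299$ is known~\cite{BSSX}. These are the best ratios we are aware of. On the other side, no algorithm beats $1-e^{1-e}\approx0.8206$, by a result of Chierichetti, Giacchini, Panconesi, and Vattani~\cite{CGPV} that sharpens the bound $0.823$ of~\cite{MOS}.

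Our starting point is the work of Chen, Huang, Li, and Tang~\cite{CHLT} on prophet secretary matching, the version with non-identical distributions in random order. Their analysis shares a feature with the i.i.d.\ literature on which it builds. The offline optimum, or \emph{prophet}, enters only through constraints on its matching probabilities at each offline vertex, such as the $1-\ln2$ constraint of~\cite{MOS,JL}. Such constraints miss global obstacles. For example, they allow online vertices with two random neighbors each to be matched without loss until more than half of the offline side is used, although the resulting random graph then has a giant component with more edges than vertices. In this work we return to the i.i.d.\ problem and use a global property of the prophet in place of the local constraints.

\subsection{Our Contributions}

\paragraph{Result for General Instances.}
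We design a $0.749$-competitive algorithm for edge-weighted matching with free disposal, which contains the unweighted and vertex-weighted problems. It needs no assumption on the arrival rates, and it also improves the ratio known for integral rates. For the unweighted problem, the gain over $0.716$ is more than twice the total gain from $0.702$ to $0.716$. The algorithm solves the basic matching LP before each arrival and follows the solution. As in earlier work, the ratio is for a large number of arrivals. A simpler version is $\frac{e}{e+1}\approx0.731$-competitive for every number of arrivals.

\paragraph{Technique: Concavity.}
Let $F(\xi)$ be the expected maximum matching of a Poisson sample with rate vector $\xi$. This function is concave. To use concavity, we enlarge the set of types by \emph{committed} types, which have a single edge. Matching an online vertex to $u$ has the same effect on the future optimum as adding a vertex committed to $u$. Hence the damage done by an online decision is a directional derivative of $F$, and concavity bounds it by the value of $F$ on an instance made of committed types only. That instance is a union of stars, so its value is explicit.

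\paragraph{Technique: A Slowly Shrinking Horizon.}
Our potential is the prophet's value on an imaginary sample of expected size $m$. The obvious choice for $m$ is the number of remaining arrivals, and it gives $\frac e{e+1}$. We obtain $0.749$ by decreasing $m$ more slowly at first and faster near the end.

\paragraph{Result for Instances with Small Codegree.}
The \emph{codegree} of two offline vertices is the expected number of arrivals adjacent to both. For unweighted instances with all codegrees at most $\varepsilon$, we give an algorithm with ratio $1-e^{1-e}-O(\sqrt\varepsilon)$. The construction behind the upper bound of~\cite{CGPV} can be made to have vanishing codegrees, so this constant is optimal. In particular, any better impossibility result must use pairs of offline vertices that share a constant arrival rate.

\paragraph{Limitations.}
We do not determine the optimal ratio for general instances, which now lies between $0.749$ and $0.8207$. We conjecture that it is $1-e^{1-e}$ in the unweighted case. Our proofs need identical distributions, and they need free disposal when the edges are weighted. So they do not improve the $0.641$ ratio of~\cite{CHLT} for prophet secretary matching.

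\subsection{Related Works}

Dughmi, Roughgarden, and Yan~\cite{DRY} proved that the expected rank of a Poisson sample in a matroid is concave. The same proof works for gross substitutes functions, through their local characterization~\cite{RGP,HM}. We include it for matchings, and we do not claim the concavity itself as new. The closest use of it that we know is by Esfandiari and Hajiaghayi~\cite{EH}, who beat $1-1/e$ by $10^{-6}$ for matroid prophet secretary. They also take the prophet's value on a rescaled reference instance as a potential. Potentials based on the residual optimum go back to~\cite{KW,EHKS}. What is new here is the comparison with committed types. The form it takes in Lemma~\ref{lem:tangent} resembles the interpolation bounds for sparse random graphs~\cite{BGT}.

Re-solving an LP is a standard heuristic in revenue management~\cite{JK}. Letting the allowed matching rate grow with time is the idea behind the multistage algorithms of~\cite{Yan,CHLT}. Following the optimum of a sample that contains the current arrival, as we do in Appendix~\ref{app:gs}, is in the spirit of~\cite{KRTV}.

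For edge weights without free disposal, i.i.d.\ arrivals admit the ratios $0.645$~\cite{Yan}, $0.650$~\cite{QFZW} and $0.662$~\cite{Yan25}, and no ratio above $0.703$~\cite{HSY}. For offline agents with general submodular valuations, greedy is $(1-1/e)$-competitive on i.i.d.\ items, and this is optimal in polynomial time unless $\mathrm{NP}=\mathrm{RP}$~\cite{KPV}.

\section{Online Stochastic Matching}

\subsection{Model}

There is a set $U$ of offline vertices, a finite set $V$ of online types with probabilities $p_v>0$, and a weight $w_{uv}\ge0$ for each pair. These data and the number $n$ of arrivals are known. The types of the arrivals are drawn independently from $p$. Each arrival is immediately assigned to one offline vertex or discarded. An offline vertex may receive several arrivals, and it earns the largest weight among them. This is the free disposal model of~\cite{FKMMP}.

If every $w_{uv}$ is $0$ or $w_u$, a second assignment to $u$ earns nothing, and we recover vertex-weighted matching. The case $w_u=1$ is unweighted matching.

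Let $\OPT_k$ be the expected weight of a maximum matching of $k$ independent arrivals. An algorithm is $\Gamma$-competitive if its expected earnings $\ALG$ are at least $\Gamma\cdot\OPT_n$.

\paragraph{Residual Weights.}
After assigning an arrival of type $v$ to $u$, we collect $w_{uv}$ and replace each $w_{uv'}$ by $(w_{uv'}-w_{uv})^+$. The total amount collected equals the earnings. Thus every state of the algorithm is again an instance of the problem. Below, $w$ denotes the current residual weights, and the superscript ``$\new$'' refers to the weights after one more arrival.

\subsection{Our Result}

\begin{theorem}\label{thm:main}
There is a polynomial-time algorithm for edge-weighted online stochastic matching with free disposal that is $0.749$-competitive whenever $n\ge10^7$.
\end{theorem}

Section~\ref{sec:framework} develops the tools. Section~\ref{sec:warmup} uses them to prove the ratio $\frac e{e+1}$ for every $n$, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}.

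\subsection{The Concave Prophet}\label{sec:framework}

\subsubsection{Committed Types}

For each pair $(u,v)$ we introduce a \emph{committed type} $[u,v]$, whose only edge goes to $u$ and has weight $w_{uv}$. We also introduce a \emph{null type} with no edges. These types appear only in the analysis. For a multiset $R$ of types, let $f(R)$ be the maximum weight of a matching between $R$ and $U$. We write $R+a$ for $R$ with one more vertex of type $a$.

\begin{lemma}\label{lem:commit}
Suppose that an arrival of type $v$ is assigned to $u$. For every multiset $R$ of types in $V$,
\[
w_{uv}+f^{\new}(R)=f(R+[u,v]).
\]
\end{lemma}

\begin{proof}
Let $f_{-u}$ be the optimum without $u$. By considering the partner of $u$, we have
\[
f(R+[u,v])=\max\Big\{w_{uv}+f_{-u}(R),\ \max_{v'\in R}\big(w_{uv'}+f_{-u}(R-v')\big)\Big\}.
\]
Since $f_{-u}(R-v')\le f_{-u}(R)$, replacing $w_{uv'}$ by $\max\{w_{uv'},w_{uv}\}$ does not change the right side. Subtracting $w_{uv}$ then gives $f^{\new}(R)$.
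\end{proof}

\subsubsection{Concavity}

For types $a$ and $b$, possibly equal, define
\[
K_R(a,b)=f(R+a)+f(R+b)-f(R+a+b)-f(R).
\]

\begin{lemma}\label{lem:exchange}
For every $R$ and all types $a,b,c$, not necessarily distinct,
\begin{equation}\label{eq:gs}
K_R(a,b)\ge0\qquad\text{and}\qquad K_R(a,b)\ge\min\{K_R(a,c),K_R(c,b)\}.
\end{equation}
\end{lemma}

\begin{proof}
Regard $a,b,c$ as three new vertices. Take an optimal matching of $R+a+b$ and an optimal matching of $R+c$. Their union consists of alternating paths and cycles. Each of $a,b,c$ has degree at most one, so it is an end of a path, possibly a path with no edges.

A path joining two distinct online vertices has even length, so its end edges belong to different matchings. Hence $a$ and $b$ lie on different paths, and one of these paths avoids $c$. Suppose it is the path of $a$. Exchanging the two matchings along it gives matchings of $R+b$ and of $R+a+c$. Therefore
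\[
f(R+a+b)+f(R+c)\le f(R+a+c)+f(R+b),
\]
which says that $K_R(a,b)\ge K_R(a,c)$. The other case gives $K_R(a,b)\ge K_R(c,b)$. The first inequality in~\eqref{eq:gs} follows by taking $c$ to be null.
\end{proof}

For a nonnegative vector $\xi$ indexed by types, a \emph{Poisson sample with rates $\xi$} contains an independent $\mathrm{Poisson}(\xi_a)$ number of vertices of each type $a$. Let $F(\xi)=\E f(R)$ for such a sample $R$.

\begin{lemma}\label{lem:concave}
The matrix $K_R$ is positive semidefinite. The function $F$ is concave, and
\[
\partial_aF(\xi)=\E\big[f(R+a)-f(R)\big].
\]
\end{lemma}

\begin{proof}
For $t\ge0$, the relation $K_R(a,b)>t$ is symmetric, and it is transitive by~\eqref{eq:gs}. Its indicator matrix thus consists of disjoint all-ones diagonal blocks and zeros elsewhere, so it is positive semidefinite. Integrating these matrices over $t\ge0$ gives $K_R$.

Since $f(R)=O(|R|)$, we may differentiate the series defining $F$ term by term. This gives the stated gradient, and then $\partial_a\partial_bF=-\E K_R(a,b)$.
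\end{proof}

The first inequality in~\eqref{eq:gs} also shows that $\OPT_k$ is concave in $k$. Let $N\sim\mathrm{Poisson}(n)$, so that $F(np)=\E\OPT_N$. We have $\OPT_N\ge\min\{N/n,1\}\OPT_n$ and $\E(n-N)^+=\frac12\E|N-n|\le\frac12\sqrt n$. Together with Jensen's inequality, this gives
\begin{equation}\label{eq:poisson}
\Big(1-\frac1{2\sqrt n}\Big)\OPT_n\ \le\ F(np)\ \le\ \OPT_n .
\end{equation}

\subsubsection{Re-solving}

Our algorithms are specified by a sequence of \emph{horizons} $m_1,\dots,m_n>0$.

\begin{tcolorbox}[title=Re-solving with Horizons]
For $k$ from $1$ to $n$:
\begin{enumerate}[(1)]
\item Let $m=m_k$. With the current residual weights, solve
\begin{align*}
\max_{x\ge0}:\quad&\sum_{u,v}w_{uv}x_{uv}\\
\text{subject to}:\quad&\sum_ux_{uv}\le p_v\quad\forall v\in V,\qquad\quad\sum_vx_{uv}\le\frac1m\quad\forall u\in U.
\end{align*}
\item If arrival $k$ has type $v$, assign it to $u$ with probability $x_{uv}/p_v$. Discard it with the remaining probability.
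\end{enumerate}
\end{tcolorbox}

Fix one step. Let $L$ be the value of the LP, which is also the expected gain of the step. Let $q$ be the vector that puts $x_{uv}$ on the committed type $[u,v]$ and zero elsewhere.

\begin{lemma}\label{lem:lp}
We have $F(mp)\le mL$, and $F(zmq)\ge(1-e^{-z})\,mL$ for every $z\ge0$.
\end{lemma}

\begin{proof}
Take a maximum matching of a Poisson sample with rates $mp$. The probabilities that $u$ is matched to type $v$, divided by $m$, are feasible for the LP. This proves the first claim.

For the second, let $X_u(t)=m\sum_{v:w_{uv}>t}x_{uv}$, which lies in $[0,1]$. In a sample of committed types, each offline vertex takes its heaviest neighbor. Hence
\[
F(zmq)=\sum_u\int_0^\infty\big(1-e^{-zX_u(t)}\big)\,dt\ \ge\ (1-e^{-z})\sum_u\int_0^\infty X_u(t)\,dt=(1-e^{-z})\,mL.\qedhere
\]
\end{proof}

\subsection{Warm-up: the True Horizon}\label{sec:warmup}

\begin{theorem}\label{thm:warmup}
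For every $n$, Re-solving with the horizons $m_k=n-k+1$ is $\frac e{e+1}$-competitive.
\end{theorem}

\begin{proof}
Consider a step with $m$ arrivals left, including the current one. In this proof $\OPT_m$ refers to the current residual weights. Complete $q$ to a probability distribution $\bar q$ by putting the missing mass on the null type. Let $g(\alpha)$ be the expectation of $f$ on $m$ independent draws from $(1-\alpha)p+\alpha\bar q$.

The function $g$ is linear if $m=1$. Otherwise let $d=\bar q-p$, whose entries sum to zero. Then $g''(\alpha)=-m(m-1)\,\E[d^{\top}K_R\,d]\le0$, where $R$ consists of $m-2$ draws. In both cases $g'(0)\ge g(1)-g(0)$.

The proof of Lemma~\ref{lem:lp} gives $g(0)\le mL$. It also gives $g(1)\ge(1-1/e)mL$, because $1-(1-X/m)^m\ge1-e^{-X}$. Hence $g'(0)\ge-mL/e$.

On the other hand, $g'(0)/m$ is the change in the expectation of $f$ when one of the $m$ draws is taken from $\bar q$ instead of $p$. By Lemma~\ref{lem:commit},
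\[
\frac{g'(0)}m=L+\E\OPT^{\new}_{m-1}-\OPT_m .
\]
Therefore $\OPT_m-\E\OPT^{\new}_{m-1}\le(1+1/e)L$. Summing over the steps and taking expectations gives $\OPT_n\le(1+1/e)\ALG$ for the original instance.
\end{proof}

\subsection{A Slowly Shrinking Horizon}\label{sec:main}

With Poisson samples, the horizon need not drop by exactly one in each step. The next lemma gives the cost of dropping it by $1/z$.

\begin{lemma}\label{lem:step}
Let $z>0$ and $m'=m-1/z\ge0$. In a step with horizon $m$,
\[
L+\E F^{\new}(m'p)\ \ge\ F(mp)-\frac{e^{-z}}z\,L .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:commit} and the gradient formula, the left side equals $F(m'p)+q\cdot\nabla F(m'p)$. By concavity, this is at least $F(m'p+q)$. The point $m'p+q$ is the convex combination
\[
m'p+q=\Big(1-\frac1{zm}\Big)\cdot mp+\frac1{zm}\cdot zmq .
\]
Concavity and Lemma~\ref{lem:lp} now give
\[
F(m'p+q)\ \ge\ F(mp)+\frac{F(zmq)-F(mp)}{zm}\ \ge\ F(mp)-\frac{e^{-z}}z\,L.\qedhere
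\]
\end{proof}

Define
\[
\zeta(z)=z+e^{-z}\ge1\qquad\text{and}\qquad c^*(z)=\frac z{\zeta(z)}.
\]
The function $c^*$ is increasing.

\begin{lemma}\label{lem:schedule}
Let $z_1\ge\dots\ge z_n>0$, and let $m_{n+1}=0$ and $m_k=m_{k+1}+1/z_k$. Let $c_{n+1}=0$ and
\begin{equation}\label{eq:rec}
c^*(z_k)-c_k=\Big(\frac{m_{k+1}}{m_k}\Big)^{\zeta(z_k)}\big(c^*(z_k)-c_{k+1}\big).
\end{equation}
From any state, the expected gain of Re-solving in steps $k,\dots,n$ is at least $c_kF(m_kp)$.
\end{lemma}

\begin{proof}
We use backward induction on $k$. The case $k=n+1$ is trivial. The recurrence and the monotonicity of $c^*$ give $0\le c_{k+1}\le c^*(z_k)$.

Write $z=z_k$, $m=m_k$ and $c=c_{k+1}$. By the induction hypothesis and Lemma~\ref{lem:step}, the expected gain is at least
\[
L+c\Big(F(mp)-\frac{\zeta(z)}zL\Big)=cF(mp)+\big(c^*(z)-c\big)\frac{\zeta(z)}zL .
\]
Since $L\ge F(mp)/m$, this is at least $F(mp)$ times $c+(c^*(z)-c)\frac{\zeta(z)}{zm}$. Bernoulli's inequality gives
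\[
\frac{\zeta(z)}{zm}\ \ge\ 1-\Big(1-\frac1{zm}\Big)^{\zeta(z)}=1-\Big(\frac{m_{k+1}}{m_k}\Big)^{\zeta(z)},
\]
so the factor is at least $c_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First suppose that $n$ is a multiple of $2000$. We use the six phases of Table~\ref{tab}, with $z_k$ constant within each phase. A phase in which $m/n$ falls from $s$ to $s'$ takes $z(s-s')n$ steps. These numbers are integers and sum to $n$, and $m_1=n$. The horizon is close to $n(1-t)^{2/3}$ after a fraction $t$ of the arrivals.

\begin{table}[h]
\centering
\begin{tabular}{cccccc}
\toprule
$s\to s'$ & $z$ & steps$/n$ & $c^*(z)\ge$ & $(s'/s)^{\zeta(z)}\le$ & $c_{\mathrm{start}}\ge$\\
\midrule
$1\to0.8$    & $1.42$ & $0.2840$ & $0.85453$ & $0.69019$ & $0.74935$\\
$0.8\to0.6$  & $1.25$ & $0.2500$ & $0.81353$ & $0.64274$ & $0.70214$\\
$0.6\to0.4$  & $1.05$ & $0.2100$ & $0.75003$ & $0.56688$ & $0.64023$\\
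$0.4\to0.2$  & $0.82$ & $0.1640$ & $0.65057$ & $0.41742$ & $0.55634$\\
$0.2\to0.05$ & $0.53$ & $0.0795$ & $0.47380$ & $0.21210$ & $0.42484$\\
$0.05\to0$   & $0.25$ & $0.0125$ & $0.24300$ & $0$       & $0.24300$\\
\bottomrule
\end{tabular}
\caption{The schedule. The last column is computed from the bottom up.}\label{tab}
\end{table}

Within a phase, the recurrence~\eqref{eq:rec} telescopes to
\[
c_{\mathrm{start}}=c^*(z)-(s'/s)^{\zeta(z)}\big(c^*(z)-c_{\mathrm{end}}\big).
\]
The right side increases with $c^*(z)$ and $c_{\mathrm{end}}$, and it decreases with $(s'/s)^{\zeta(z)}$. So the rounded entries of the table give valid lower bounds. By Lemma~\ref{lem:schedule}, $\ALG\ge0.74935\,F(np)$.

For general $n$, use only the first $n'$ arrivals, where $n'$ is the largest multiple of $2000$ not exceeding $n$. By~\e{}qref{eq:poisson} and $\OPT_{n'}\ge\frac{n'}n\OPT_n$, the competitive ratio is at least
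\[
0.74935\,\Big(1-\frac1{2\sqrt{n'}}\Big)\frac{n'}n .
\]
This exceeds $0.749$ for $n\ge10^7$. The algorithm solves one LP per arrival.
\end{proof}

The same proof applies when the offline vertices are agents with gross substitutes valuations. See Appendix~\ref{app:gs}.

\section{Instances with Small Codegree}

\subsection{Preliminaries}

In this section the instance is unweighted, and $N(v)\subseteq U$ is the neighborhood of type $v$. The \emph{codegree} of distinct $u,u'\in U$ is
\[
n\sum_{v:\,u,u'\in N(v)}p_v .
\]
Define $b(y)=1-y+y\ln y$ for $y\in(0,1]$. This function is convex and $b(1)=0$.

The next lemma says that if offline vertices are removed independently, then the arrival rate that can still be served is large compared with the prophet's value. It holds for every instance.

\begin{lemma}\label{lem:tangent}
Let $\lambda$ be a rate vector on $V$. Let $J$ contain each $u\in U$ independently with probability $y_u\in(0,1]$. For every $S\subseteq U$,
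\[
F(\lambda)\ \le\ |S|+\sum_{u\notin S}b(y_u)+\sum_v\lambda_v\Prb\big[(N(v)\setminus S)\cap J\ne\emptyset\big].
\]
\end{lemma}

\begin{proof}
Deleting $S$ reduces any matching by at most $|S|$, so it suffices to treat $S=\emptyset$. Let $\eta$ put rate $\ln(1/y_u)$ on a type adjacent only to $u$, for each $u$. In a sample with rates $\eta$, the unmatched offline vertices are distributed as $J$. Hence
\[
F(\eta)=\sum_u(1-y_u),\qquad\eta\cdot\nabla F(\eta)=\sum_uy_u\ln\frac1{y_u},\qquad\partial_vF(\eta)=\Prb[N(v)\cap J\ne\emptyset].
\]
The claim is the tangent inequality $F(\lambda)\le F(\eta)+\nabla F(\eta)\cdot(\lambda-\eta)$.
\end{proof}

\subsection{Overview of Our Result}

\begin{theorem}\label{thm:codegree}
Let $0<\varepsilon\le1$, and let $n$ be sufficiently large in terms of $\varepsilon$. On unweighted instances with all codegrees at most $\varepsilon$, there is an algorithm with competitive ratio $1-e^{1-e}-O(\sqrt\varepsilon)$. Conversely, for every $\varepsilon>0$ there are such instances, with arbitrarily large $n$, on which no algorithm has ratio above $1-e^{1-e}+\varepsilon$.
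\end{theorem}

The constant arises as follows. Suppose that the prophet matches all of $U$ and that each offline vertex is still free with probability $y$, independently. By Lemma~\ref{lem:tangent}, arrivals with a free neighbor come at rate at least $(1-b(y))|U|$. The equation $y'=-(1-b(y))$ with $y(0)=1$ has the solution $y(t)=e^{1-e^t}$.

Our algorithm enforces the independence by discarding a few arrivals and retiring a few free vertices. Small codegrees make both corrections cheap.

\subsection{Routing with Independent Retirement}

Let $T=\lceil\varepsilon^{-1/2}\rceil$ and $\delta=1/T$, so that $\delta\le\sqrt\varepsilon\le2\delta$. We may assume that $\varepsilon$ is below any fixed constant. All constants in $O(\cdot)$ are absolute.

\paragraph{Poisson Arrivals.}
Let $\lambda=(1-\delta)np$. The algorithm simulates a Poisson process on $[0,1]$ with rates $\lambda$. It takes the types of the first $n$ points from the real arrivals and draws any further types itself.

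Let $N\sim\mathrm{Poisson}((1-\delta)n)$ be the number of points. The expected number of matches that are only simulated is at most
\[
\E\big[\OPT_N\mathbf 1_{N>n}\big]\le\OPT_n\cdot\E\big[(N/n)\mathbf 1_{N>n}\big],
\]
which is at most $\delta\OPT_n$ for large $n$. By concavity and~\eqref{eq:poisson}, $F(\lambda)\ge(1-2\delta)\OPT_n$ for large $n$. It therefore suffices to compare with $F(\lambda)$ under Poisson arrivals.

\paragraph{Rounds.}
Divide $[0,1]$ into rounds $k=0,\dots,T-1$ of length $\delta$. Define
\[
\theta_k=(1+\delta)^k\le e\qquad\text{and}\qquad\tau_k=\theta_k-1,
\]
so that $\tau_{k+1}=\tau_k+\delta\theta_k$. The algorithm keeps a set $J$ of \emph{available} vertices, all unmatched, which changes only between rounds. It also keeps deterministic numbers $y_u$. Initially $J=U$ and $y_u=1$. We maintain the following invariant at the start of round $k$:
\begin{equation}\label{eq:inv}
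\text{$y_u\ge e^{-\tau_k}$, and each $u$ is in $J$ independently with probability $\hat y_u=y_ue^{-k\delta^2}$.}
\end{equation}
In particular, $e^{-\delta}y_u\le\hat y_u\le y_u$ and $\hat y_u\ge e^{-e}$.

\paragraph{Routing Rules.}
A \emph{routing rule} is a distribution over ordered subsets $\pi$ of $U$. Each arrival, of type $v$ say, draws its own $\pi$. It is routed to the first vertex of $\pi$ that lies in $N(v)\cap J$, if there is one.

Let $\ell_u(J)$ be the total rate that would be routed to $u$ if $u$ were available. It depends only on $J\setminus\{u\}$. Let $\bar\ell_u$ be its expectation under~\eqref{eq:inv}.

\begin{tcolorbox}[title=Routing with Independent Retirement]
In round $k$:
\begin{enumerate}[(1)]
\item Choose a routing rule that maximizes $W_k=\sum_u\hat y_u\bar\ell_u$ subject to $\bar\ell_u\le\theta_k$ for all $u$. This choice does not depend on the realized $J$.
\item Keep each arrival routed to $u\in J$ with probability $\min\{1,(\bar\ell_u+\delta)/\ell_u(J)\}$. Match $u$ to the first arrival kept for it.
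\item For each $u\in J$, generate dummy points at rate $(\bar\ell_u+\delta-\ell_u(J))^+$.
\item At the end of the round, remove from $J$ each vertex that received a kept arrival or a dummy point. Multiply each $y_u$ by $e^{-\delta\bar\ell_u}$.
\end{enumerate}
\end{tcolorbox}

Given $J$, the vertices of $J$ receive independent Poisson processes of kept arrivals and dummy points. Their rates $\bar\ell_u+\delta$ do not depend on $J$. Together with $\bar\ell_u\le\theta_k$, this preserves~\eqref{eq:inv}.

Let $X_k=\sum_u(1-y_u)$ at the start of round $k$. Let $\beta_k=b(e^{-\tau_k})/(1-e^{-\tau_k})$ for $k\ge1$, and let $\beta_0=0$. Note that $0\le\beta_k\le1$.

\begin{lemma}\label{lem:rate}
$W_k\ge e^{-\delta}\big(F(\lambda)-\beta_kX_k\big)$.
\end{lemma}

\begin{proof}
The function $g(A)=\sum_v\lambda_v\Prb[N(v)\cap A\cap J\ne\emptyset]$ is monotone and submodular. For a fixed ordered subset $\pi$, the vector $(\hat y_u\bar\ell_u)_u$ is the greedy vector of $g$ along $\pi$. These vectors are the vertices of the polymatroid of $g$, so routing rules realize the whole polymatroid. By the min-max formula for a polymatroid intersected with a box~\cite{Edm}, some $S\subseteq U$ satisfies
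\[
W_k=\theta_k\sum_{u\in S}\hat y_u+g(U\setminus S).
\]
Replacing the probabilities $\hat y$ by $y$ increases each term by a factor of at most $e^\delta$. Hence Lemma~\ref{lem:tangent} gives
\[
e^\delta W_k\ \ge\ F(\lambda)-\sum_{u\notin S}b(y_u)-\sum_{u\in S}(1-\theta_ky_u).
\]
Both $b(y)$ and $1-\theta_ky$ are convex in $y$. Both equal $b(e^{-\tau_k})$ at $y=e^{-\tau_k}$, and both are at most zero at $y=1$. So both are at most $\beta_k(1-y)$ on $[e^{-\tau_k},1]$, which contains every $y_u$.
\end{proof}

\begin{lemma}\label{lem:variance}
The expected number of matches in round $k$ is at least $(1-O(\delta))\,\delta W_k$.
\end{lemma}

\begin{proof}
For $u\in\pi\cap N(v)$, let $B(v,\pi,u)$ be the set of neighbors of $v$ that precede $u$ in $\pi$. Then
\[
\ell_u(J)=\E_\pi\sum_{v:\,u\in\pi\cap N(v)}\lambda_v\,\mathbf 1\big[B(v,\pi,u)\cap J=\emptyset\big].
\]
Let $\Delta_{uu'}$ be the increase of $\ell_u$ when $u'$ changes from available to unavailable. Only types adjacent to both $u$ and $u'$ contribute to it, so $0\le\Delta_{uu'}\le\varepsilon$. The Efron--Stein inequality gives
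\[
\Var\ell_u\ \le\ \varepsilon\sum_{u'\ne u}(1-\hat y_{u'})\E\Delta_{uu'}
=\varepsilon\,\E_\pi\sum_{v:\,u\in\pi\cap N(v)}\lambda_v\,|B(v,\pi,u)|\,\Prb\big[B(v,\pi,u)\cap J=\emptyset\big].
\]
Now sum over $u$. For a pair $(v,\pi)$ with $\pi\cap N(v)\ne\emptyset$, the coefficient of $\lambda_v$ is at most $\sum_ii(1-e^{-e})^i=O(1)$. The same pair is routed with probability at least $e^{-e}$. Hence $\sum_u\Var\ell_u=O(\varepsilon)W_k$.

Since $(t-\delta)^+\le t^2/(4\delta)$ for all real $t$, the expected rate of kept arrivals is
\[
\sum_u\hat y_u\E\min\{\ell_u,\bar\ell_u+\delta\}\ \ge\ W_k-\frac1{4\delta}\sum_u\Var\ell_u\ \ge\ (1-O(\delta))W_k .
\]
Finally, a vertex with kept rate $r\le e+1$ is matched with probability $1-e^{-\delta r}\ge(1-O(\delta))\delta r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codegree}, algorithmic part]
We have $X_{k+1}-X_k=\sum_uy_u(1-e^{-\delta\bar\ell_u})$, which is $(1\pm O(\delta))\delta W_k$. By Lemma~\ref{lem:variance}, the expected number of matches is therefore at least $(1-O(\delta))X_T$. By Lemma~\ref{lem:rate} and $X_{k+1}\ge X_k$, there is a number $\rho=1-O(\delta)\in(0,1]$ such that
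\[
X_{k+1}\ge X_k+\rho\delta\big(F(\lambda)-\beta_kX_k\big).
\]
Let $a_k=1-e^{-\tau_k}$. Since $\theta_ke^{-\tau_k}=1-b(e^{-\tau_k})$, we have
\[
a_{k+1}\le a_k+\delta\theta_ke^{-\tau_k}=a_k+\delta(1-\beta_ka_k).
\]
The lower bound on $X_{k+1}$ is nondecreasing in $X_k$. Induction therefore gives $X_k\ge\rho\,a_kF(\lambda)$. It remains to note that $a_T=1-e^{1-(1+\delta)^T}=1-e^{1-e}-O(\delta)$.
\end{proof}

\subsection{A Matching Upper Bound}

The instance below is a bounded-degree version of the construction of~\cite{CGPV}. Its degree distribution is the soliton distribution of Luby~\cite{Luby}. We include the argument in order to check the codegrees.

In a hypergraph, call a vertex \emph{identifiable} if it is removed by the following process: while some edge has exactly one remaining vertex, remove that vertex.

\begin{fact}[Darling and Norris~\cite{DN}]\label{fact:dn}
Let $\gamma(t)=\sum_{d=1}^D\gamma_dt^d$ with $\gamma_d\ge0$. On $M$ vertices, place an independent $\mathrm{Poisson}(M\gamma_d)$ number of uniformly random edges of size $d$, for each $d$. Suppose that $\gamma'(t)+\ln(1-t)$ is positive on $[0,t^*)$ and negative on $(t^*,1)$, where $0<t^*<1$. Then the fraction of identifiable vertices converges to $t^*$ in probability as $M\to\infty$.
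\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:codegree}, upper bound]
Fix a small $\alpha>0$ and a large $D$. Let $\gamma_1=\alpha$, and let $\gamma_d=\frac1{d(d-1)}$ for $2\le d\le D$. There are $M$ offline vertices and $n=2M$ arrivals. With probability $\gamma_d/2$, an arrival is adjacent to a uniformly random set of $d$ offline vertices. With the remaining probability it has no neighbors. Every codegree equals $(D-1)/(M-1)$, which tends to zero with $M$.

\paragraph{The Prophet.}
We have $\gamma'(t)+\ln(1-t)=\alpha-\sum_{i\ge D}t^i/i$. This function is decreasing, and its zero $t^*$ tends to $1$ as $D\to\infty$. Each identifiable vertex can be matched to the edge that removes it, and these edges are distinct. By Fact~\ref{fact:dn} and~\eqref{eq:poisson}, $\OPT_n\ge(t^*-o(1))M$.

\paragraph{The Algorithm.}
Suppose that a fraction $y$ of the offline vertices is free. The next arrival has a free neighbor with probability at most $\frac12(\alpha+\sigma(y))+O(D^2/M)$, where
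\[
\sigma(y)=\sum_{d\ge2}\frac{1-(1-y)^d}{d(d-1)}=y(1-\ln y).
\]
This function is concave. So, for any algorithm, the expected free fraction $\bar y_k$ after $k$ arrivals satisfies
\[
\bar y_{k+1}\ge\bar y_k-\frac{\sigma(\bar y_k)+\alpha+o(1)}{2M}.
\]
The solution $e^{1-e^t}$ of $y'=-\sigma(y)$ with $y(0)=1$ stays above $0.17$ for $t\le1$, and $\sigma$ is Lipschitz on $[0.1,1]$. Gr\"onwall's inequality gives $\bar y_n\ge e^{1-e}-O(\alpha)-o(1)$. The claim follows by choosing $\alpha$ small, then $D$ large, and then $M$ large.
\end{proof}

\appendix

\section{Gross Substitutes Valuations}\label{app:gs}

Suppose that each offline vertex $u$ is an agent with a monotone valuation $f_u$ on finite multisets of types, with $f_u(\emptyset)=0$. We assume that $f_u$ is gross substitutes when copies of a type are regarded as distinct items. The arrivals are items, and the goal is to maximize the sum of the agents' values. Free disposal matching is the case of unit-demand agents. Weighted matroid rank functions are another example.

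\begin{fact}[\cite{RGP,LLN,PL}]\label{fact:gs}
A valuation is gross substitutes if and only if it satisfies~\eqref{eq:gs}. If every $f_u$ is gross substitutes, then so is the optimal welfare $f(R)$, and an optimal allocation can be computed in polynomial time with value queries.
\end{fact}

\begin{theorem}
For $n\ge10^7$, there is a $0.749$-competitive algorithm for i.i.d.\ items and agents with gross substitutes valuations. It runs in expected polynomial time, using value queries and samples from $p$.
\end{theorem}

\begin{proof}
The residual valuation of an agent is its marginal valuation given the items it holds. The committed type $[u,v]$ acts as $v$ for agent $u$ and is worthless to all other agents. Taking marginals and adding these types both preserve~\eqref{eq:gs}. So Lemma~\ref{lem:concave} and inequality~\eqref{eq:poisson} hold for the optimal welfare $f$, by Fact~\ref{fact:gs}. By monotonicity, an optimal allocation may give $[u,v]$ to $u$. Hence Lemma~\ref{lem:commit} holds with $f_u(\{v\})$ in place of $w_{uv}$.

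We replace the LP by sampling. In a step with horizon $m$, draw a Poisson sample with rates $mp$ and add the arriving item. Shuffle these items, compute an optimal allocation, and give the arriving item to the agent that receives it. Let $x_{uv}$ be the probability that the arrival has type $v$ and goes to $u$, and define $q$ from $x$ as before.

Let $S_u$ be the bundle of $u$ when the same procedure is applied to a Poisson sample with rates $mp$ alone. By the Mecke formula, $S_u$ contains $mx_{uv}$ items of type $v$ in expectation. Put $L=F(mp)/m=\frac1m\sum_u\E f_u(S_u)$. By submodularity, the expected gain $G=\sum_{u,v}x_{uv}f_u(\{v\})$ of the step is at least $L$.

Let $R_z$ be a Poisson sample with rates $(zmx_{uv})_v$, independent of $S_u$, and let $H_u(z)=\E f_u(R_z)$. Submodularity and monotonicity give
\[
H_u'(z)=\E\sum_{i\in S_u}\big(f_u(R_z+i)-f_u(R_z)\big)\ \ge\ \E f_u(S_u)-H_u(z).
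\]
Hence $F(zmq)=\sum_uH_u(z)\ge(1-e^{-z})mL$, so Lemma~\ref{lem:lp} holds. The proof of Lemma~\ref{lem:step} then yields
\[
G+\E F^{\new}(m'p)\ge F(mp)-\frac{e^{-z}}zL .
\]
In the proof of Lemma~\ref{lem:schedule}, the lower bound on the expected gain increases by $(1-c)(G-L)\ge0$. The rest of the proof of Theorem~\ref{thm:main} is unchanged.
\end{proof}

\end{document}
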